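\documentclass[12pt]{amsart}

\usepackage{latexsym, amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{con}[prop]{Conjecture}

\newcommand{\p}{\partial}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Global volume comparison with the AdS soliton]{Global volume comparison with the AdS soliton for manifolds with scalar curvature $R\geq -n(n-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we use nested families of area-minimizing hypersurfaces to lower the dimension of a conformally compact manifold while controlling both its scalar curvature and its renormalized volume. We deduce that, in every dimension $n\geq4$, the AdS soliton is the unique minimizer of the renormalized volume among all manifolds with $R\geq-n(n-1)$ which have the same flat conformal infinity and to which its projection onto $\mathbb{T}^{n-2}$ extends. No smallness, symmetry or spin assumption is made. The result contains the Horowitz--Myers positive energy inequality in all dimensions, and it gives a sharp comparison theorem for compact manifolds bounded by flat tori.
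\end{abstract}

\maketitle

\section{Introduction}

A lower bound on the scalar curvature directly controls only the volume of infinitesimal balls. Nevertheless, suitable Einstein metrics of negative scalar curvature are expected to have the least total volume among all metrics obeying their scalar curvature bound. The prototype is due to R.~Schoen \cite{S}.

\begin{con}\label{schoen}
On a closed hyperbolic $n$-manifold, no metric with $R\geq-n(n-1)$ has less volume than the hyperbolic metric.
\end{con}

In dimension $3$ this follows from Perelman's work. On a conformally compact manifold the volume has to be renormalized, and the first comparison theorem of this kind was proved by Brendle and Chodosh \cite{BC}, again in dimension $3$. Hu, Ji and Shi \cite{HJS} asked for a version in arbitrary dimension. For $n\geq4$ they proved that a strictly stable conformally compact Einstein metric $\tilde g$ minimizes the renormalized volume among metrics with $R\geq-n(n-1)$ which are close to $\tilde g$ in a weighted $C^1$ norm. Dahl, Kr\"oncke and McCormick \cite{DKM} extended this local theory to weaker decay. Recently McCormick \cite{Mc} proved the global comparison with hyperbolic space for all topologies in dimension $3$, together with a version for compact manifolds with boundary.

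Here we prove a global comparison theorem, in every dimension $n\geq4$, for a family of Einstein metrics which are not hyperbolic. These are the AdS solitons, also called Euclidean toral black holes. They are the models in the positive energy conjecture of Horowitz and Myers \cite{HM}, and they are the metrics used in the Dehn filling of Einstein manifolds \cite{An}. For $n\geq5$ some of their sectional curvatures are positive.

We need some definitions to state the results. Let $(T,h)$ be a flat torus of dimension $n-1$ and volume $|T|$. Let $p:T\to\mathbb{T}^{n-2}$ be a surjective homomorphism whose fibers are circles, and let $\beta$ be their length. A tensor on $[\rho_0,\infty)\times T$ is said to be $O(e^{-a\rho})$ if it and each of its covariant derivatives, measured in the hyperbolic metric $d\rho^2+e^{2\rho}h$, is bounded by a multiple of $e^{-a\rho}$.

\begin{defi}\label{filling}
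A complete, connected, orientable Riemannian manifold $(M^n,g)$ is called a filling of $(T,h,p)$ if the following hold.
\begin{enumerate}
\item $M$ is the union of a compact set and an end $[\rho_0,\infty)\times T$ on which
\begin{equation}\label{expansion}
g=d\rho^2+e^{2\rho}\left(h+e^{-(n-1)\rho}Q\right)+O(e^{-\tau\rho}),
\end{equation}
where $\tau>n-1$ and $Q$ is a smooth trace-free symmetric tensor on $T$.
\item The map $p$ extends continuously from $\{\rho_0\}\times T$ to $M$.
\end{enumerate}
With $M_b=M\setminus\{\rho>b\}$, the renormalized volume of a filling is
$$\V(g)=\lim_{b\to\infty}\left(\vol(M_b,g)-\frac{|T|}{n-1}e^{(n-1)b}\right).$$
\end{defi}

By \cite{CDLS,FG}, every $C^2$ conformally compact Einstein metric with conformal infinity $(T,[h])$ has the form (\ref{expansion}), and then $\V$ is the usual renormalized volume. If two fillings $g,\tilde g$ on the same manifold differ by $O(e^{-\tau\rho})$, then $\V(g)-\V(\tilde g)$ is the relative volume studied in \cite{HJS}.

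Write $h=d\xi^2+h_P$, where $\xi$ is arclength along the fibers of $p$ and $P$ is the hyperplane orthogonal to them. For every $\mu\in\mathbb{R}$ the metric
\begin{equation}\label{gmu}
g_\mu=\frac{dr^2}{r^2-\mu r^{3-n}}+\left(r^2-\mu r^{3-n}\right)d\xi^2+r^2h_P
\end{equation}
is Einstein. It has the form (\ref{expansion}) with $Q=\frac{\mu}{n-1}(h_P-(n-2)d\xi^2)$ and $r^{n-1}=e^{(n-1)\rho}+\mu/2+o(1)$. If $\mu=(\frac{4\pi}{(n-1)\beta})^{n-1}$, the fibers close up smoothly at $r^{n-1}=\mu$. The resulting filling, diffeomorphic to $\mathbb{R}^2\times\mathbb{T}^{n-2}$, is the \emph{AdS soliton} $\tilde g$ of $(T,h,p)$.

Our first result is the tool for all the others. It concerns weighted manifolds of dimension $m\leq n$, which we call \emph{slices}, and their renormalized volume $\W$ per unit volume of the torus at infinity (see Definition \ref{slice}). A filling with $R\geq-n(n-1)$ is an $n$-dimensional slice with $\W=\V/|T|$. An $m$-dimensional slice stands for an $n$-dimensional metric with $n-m$ translation symmetries, so the theorem is a kind of Steiner symmetrization for scalar curvature.

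\begin{thm}\label{reduction}
Let $M$ be a slice of dimension $m\geq3$ with $\W(M)<\infty$. For every $\epsilon>0$ there is a slice $\Sigma$ of dimension $m-1$, with the same $n$ and $\beta$, such that $\W(\Sigma)\leq\W(M)+\epsilon$.
\end{thm}

Combining this with a sharp inequality for surfaces, we obtain our main results.

\begin{thm}\label{main}
Let $n\geq4$, and let $(M^n,g)$ be a filling of $(T,h,p)$ with $R(g)\geq-n(n-1)$. Then
$$\V(g)\geq\V(\tilde g)=-\frac{|T|}{2(n-1)}\left(\frac{4\pi}{(n-1)\beta}\right)^{n-1}.$$
\end{thm}

\begin{thm}\label{rigidity}
If equality holds in Theorem \ref{main}, then $(M,g)$ is isometric to the AdS soliton, by an isometry which induces the identity on $T$.
\end{thm}

Thus, for the AdS soliton, the comparison and rigidity theorems of \cite{HJS} hold without any smallness assumption, and the topology is restricted only by condition (2). To our knowledge this is new even when $g$ is assumed to be Einstein. The special case of a static metric is the following.

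\begin{thm}\label{energy}
Let $m\geq3$. Let $(X^m,\gamma)$ be as in Definition \ref{filling} with $m$ in place of $n$, except that on the end
$$\gamma=d\rho^2+e^{2\rho}\left(h+e^{-m\rho}Q\right)+O(e^{-\tau\rho}),\qquad\tau>m,$$
with no condition on the trace of $Q$. If $R(\gamma)\geq-m(m-1)$, then
$$\int_T\left(m\tr_hQ+\left(\frac{4\pi}{m\beta}\right)^m\right)dv_h\geq0.$$
Equality holds only for the metric $U^{-1}dr^2+Ud\xi^2+r^2h_P$, where $U=r^2-(\frac{4\pi}{m\beta})^mr^{2-m}$.
\end{thm}

This is the Horowitz--Myers conjecture. For $m\leq7$ it was proved by Brendle and Hung \cite{BH1,BH2}, under the same topological hypothesis. We also obtain a statement for compact manifolds. It is the analogue for tori of the inequality which McCormick \cite{Mc} proposed for boundaries embedded in hyperbolic space.

\begin{thm}\label{compact}
Let $n\geq4$, and let $(\Omega^n,g)$ be compact, connected and orientable with $R(g)\geq-n(n-1)$. Suppose that $\p\Omega$ is a flat torus with outward mean curvature $H>0$, and that a homomorphism $p:\p\Omega\to\mathbb{T}^{n-2}$ as above extends continuously to $\Omega$. Let $\tilde\Omega=\{r\leq r_1\}$ be the region in an AdS soliton with the same boundary metric and the same $p$, and let $\tilde H$ be the mean curvature of its boundary. Then
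$$\vol(\Omega)-\frac1{n-1}\int_{\p\Omega}H\geq\vol(\tilde\Omega)-\frac1{n-1}\int_{\p\tilde\Omega}\tilde H.$$
If $R(g)\geq0$ and the fibers of $p$ have length $\beta$, then $\int_{\p\Omega}H\leq2\pi|\p\Omega|/\beta$.
\end{thm}

The proofs draw on several earlier ideas. Slicing by weighted minimal hypersurfaces goes back to Schoen and Yau and to Gromov and Lawson (see \cite{GL,SY}). Brendle and Hung \cite{BH1} combined it with the Fiala--Hartman theory of parallel curves on surfaces. These arguments use one hypersurface at each step and retain no information about the volume. We use a nested family of hypersurfaces instead, and select two neighboring ones which enclose at most their share of the volume. As in \cite{Si2}, their normalized distance converges to a positive Jacobi field. This field is both the weight required by the scalar curvature and the density of the volume.

For $n\geq8$ the hypersurfaces may be singular. From Bi, Hao, He, Shi and Zhu \cite{BHHSZ} and from Brendle and Wang \cite{BW} we take the idea of using a superharmonic function which blows up on the singular set. They use it to change the metric conformally. We change only the weight, which preserves the sharp constants, and we show by a Bonnet--Myers argument that the final surface avoids all singular sets.

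We do not know whether condition (2) can be dropped when $\beta$ is the length of the shortest closed geodesic of $T$. Our method also does not cover the conformal infinity $\mathbb{S}^1\times\mathbb{S}^{n-2}$.

The paper has two further sections. In Sect.2 we construct the hypersurfaces and prove Theorem \ref{reduction}. In Sect.3 we treat two-dimensional slices and then prove the other theorems. Throughout, $n\geq4$ and $x=e^{-\rho}$, and we assume, as we may, that $n-1<\tau<n$. The letter $C$ denotes positive constants which may change from line to line.

\section{Minimal Slicing and Reduction of the Dimension}

This section is devoted to Theorem \ref{reduction}. Let $2\leq m\leq n$ and $k=n-m$. For a smooth function $\psi$ on a Riemannian manifold $(M^m,g)$ put
$$S=R-2\Delta\psi-|\nabla\psi|^2,\qquad R_\psi=S-\frac1k|\nabla\psi|^2.$$
Then $R_\psi$ is the scalar curvature of $g+e^{2\psi/k}g_{\mathbb{R}^k}$. If $k=0$ we require $\psi=0$ and omit all terms containing $1/k$. A unit speed curve $c:[0,\ell]\to M$ is called \emph{unstable} if
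$$\int_0^\ell\left(4\eta'^2-(S\circ c-m)\eta^2\right)ds<0$$
for some Lipschitz function $\eta$ with $\eta(0)=\eta(\ell)=0$. The constant $m$ leaves room for a small error at each step of the reduction. A curve with an unstable subarc is unstable.

\begin{defi}\label{slice}
An $m$-dimensional slice consists of a connected orientable Riemannian manifold $(M^m,g)$ without boundary, possibly incomplete, a smooth function $\psi$ and a continuous function $\theta>0$, with the following properties.
\begin{enumerate}
\item[(a)] $M$ contains, as a closed subset, an end $E=[\rho_0,\infty)\times T$, where $(T,h)$ is a flat $(m-1)$-torus. On $E$ we have $|\theta-1|\leq Cx^\tau$ and, for a smooth symmetric tensor $Q$ on $T$,
\begin{align*}
g&=x^{-2}\left(dx^2+h+x^{n-1}Q\right)+O(x^\tau),\\
\psi&=k\rho-\tfrac12x^{n-1}\tr_hQ+O(x^\tau).
\end{align*}
\item[(b)] A surjective homomorphism $p:T\to\mathbb{T}^{m-2}$, whose fibers are circles of length $\beta$, extends continuously to $M$.
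\item[(c)] $R_\psi\geq-n(n-1)\theta^{2/n}$.
\item[(d)] There is a compact set $K\subset M$ such that every curve which starts in $E$ and is not contained in $K\cup E$ is unstable.
\end{enumerate}
We put
$$\W(M)=\lim_{b\to\infty}\left(\frac1{|T|}\int_{M_b}\theta e^\psi dv_g-\frac{e^{(n-1)b}}{n-1}\right)\in(-\infty,\infty].$$
\end{defi}

The limit exists because, on $E$,
\begin{equation}\label{density}
\theta e^\psi dv_g=(1+\omega)x^{-n}dx\,dv_h,\qquad|\omega|\leq Cx^\tau.
\end{equation}

For the rest of the section fix a slice with $m\geq3$ and $\W(M)<\infty$. Fix also a surjective homomorphism $\mathbb{T}^{m-2}\to\mathbb{R}/\mathbb{Z}$ with connected kernel. Its composition with $p$ defines an infinite cyclic cover $\hat M\to M$, and a hat will denote the preimage of a subset of $M$. The corresponding cover of $T$ is a Riemannian product $T'\times\mathbb{R}$, with coordinates $(y,z)$. Here $T'$ is a flat torus which is fibered by the same circles as $T$. A generator $\sigma$ of the deck group increases $z$ by $L=|T|/|T'|$. We extend $z$ from $\hat E$ to a smooth function on $\hat M$ with $z\circ\sigma=z+L$. Sets of the form $\{x>c\}$ or $\{\rho\leq b\}$ are understood to include the complement of $\hat E$.

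Choose open sets with $K\cup E\subset U\subset\bar U\subset U'$ such that $U'\setminus E$ is relatively compact in $M$. We minimize the weighted area $\int e^\psi dA$, which is the area for the metric $e^{2\psi/(m-1)}g$. We use the standard facts about minimizing boundaries \cite{Si1}: compactness, upper and lower density bounds, De Giorgi's regularity theorem, and the bound $m-8$ for the Hausdorff dimension of the singular set.

On $\hat E$ put $\bar g=x^2g$ and $\bar\psi=\psi-k\rho$. The weighted area element is then $x^{1-n}e^{\bar\psi}dA_{\bar g}$. In the coordinates $(x,y,z)$, let $\kappa$ stand for $\bar\psi$ or for a component of $\bar g-dx^2-h$. Then (a) gives
\begin{equation}\label{coeff}
\kappa=O(x^{n-1}),\qquad\p_z\kappa=O(x^{\tau-1}),
\end{equation}
and each further coordinate derivative costs at most one power of $x$.

\begin{lem}\label{family}
There are sets $\Omega_t\subset\hat U'$, $t\in L\mathbb{Q}$, whose boundaries locally minimize weighted area in $\hat U'$, and constants $a_0,x_1,C>0$, such that:
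\begin{enumerate}
\item $\Omega_t\subset\Omega_{t'}$ for $t<t'$, and $\Omega_{t+L}=\sigma(\Omega_t)$;
\item in $\{x<a_0\}$ we have $\{z<t-x^2/a_0\}\subset\Omega_t\subset\{z<t+x^2/a_0\}$;
\item the weighted area of $\p\Omega_t$ in $\hat U'\cap\{x>a_0/2\}$ is at most $C$;
\item in $\{x\leq x_1\}$ we have $\Omega_t=\{z<t+u_t(x,y)\}$, where $u_t=O(x^2)$ uniformly in $t$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $b$, minimize the weighted perimeter in $\hat U'\cap\{\rho<b+1\}$ among subsets of $\hat U'$ which agree with $\{z<t\}$ where $\rho>b$. Minimizers exist by compactness in $L^1_{loc}$. The weighted perimeter satisfies
$$\mathrm{Per}(A\cap B)+\mathrm{Per}(A\cup B)\leq\mathrm{Per}(A)+\mathrm{Per}(B).$$
Hence, for $t\leq t'$, the intersection of a minimizer for $t$ with one for $t'$ is a minimizer for $t$. So there is a smallest minimizer $\Omega_t^b$, and these sets satisfy (1).

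Let $a=((z-z_0)^2+x^2)^{1/2}$, and let $Y$ be the $\bar g$-unit vector field in the direction of the gradient of $a$. By (\ref{coeff}), its divergence with respect to $x^{1-n}e^{\bar\psi}dv_{\bar g}$ is at most $-(n-2)/a+Cx^{n-2}$. This is negative on $B=\{a<a_0\}$ for some $a_0>0$ independent of $z_0$. Let $z_0\geq t+a_0$. By the divergence theorem on $\Omega_t^b\cap B$, removing $B$ from $\Omega^b_t$ strictly decreases the perimeter unless this intersection is a null set. So it is a null set. In the same way $B\subset\Omega_t^b$ if $z_0\leq t-a_0$. This gives (2).

For (3), compare $\Omega_t^b$ with the set which equals $\Omega_t^b$ in $\{x\leq a_0/2\}$ and $\{z<z_*\}$ elsewhere. Here $z_*\in[t,t+L]$ is congruent modulo $L$ to a fixed regular value of $z$.

Now let $b\to\infty$ along a diagonal subsequence. The limits $\Omega_t$ are locally minimizing and satisfy (1)--(3). Dilate the coordinates by $1/x$ around a point of $\{z=t\}$ with small $x$. The normalized metric and weight have uniformly bounded derivatives, and by (2) the boundary lies within distance $Cx$ of a hyperplane. De Giorgi's theorem and Schauder estimates give (4).
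\end{proof}

For an interval $I=[t,t']$ with endpoints in $L\mathbb{Q}$, put
$$w_I=1+\frac{u_{t'}-u_t}{t'-t}\geq0.$$

\begin{lem}\label{decay}
After decreasing $x_1$, we have $u_t=O(x^\tau)$ and $w_I\geq1-Cx^\tau$ on $\{x\leq x_1\}$, uniformly in $t$ and $I$. Moreover $w_I=1+O(x^\tau)$ on $\{x\leq x_1/4\}$, uniformly over any family of intervals for which $\int_{\{x_1/4<x<x_1\}}w_I\,dx\,dy$ is bounded.
\end{lem}

\begin{proof}
For a function $f(x,y)$ let $G=z-f$, and let $\bar\nu$ be the $\bar g$-unit normal of $\{G=0\}$. This graph is stationary for weighted area if and only if
$$\mathcal{H}[f]:=-x^2\left(\bar\Delta G-\bar\nabla^2G(\bar\nu,\bar\nu)+\langle dG,d\bar\psi\rangle_{\bar g}\right)+(n-1)x\langle dG,dx\rangle_{\bar g}$$
vanishes on it. By (\ref{coeff}), $\mathcal{H}[t]=O(x^n)$ for constant $t$. If each of $f_0,f_1$ is a constant plus $O(x^2)$, then $\mathcal{H}[f_1]-\mathcal{H}[f_0]=\mathcal{L}(f_1-f_0)$, where
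$$\mathcal{L}=x^2(\p_x^2+\Delta_y)-(n-1)x\p_x+a^{ij}x^2\p_i\p_j+b^ix\p_i+c$$
and $a^{ij},b^i=O(x)$. The coefficient $c$ comes from differentiating $\bar g$ and $\bar\psi$ in $z$, so $c=O(x^\tau)$ by (\ref{coeff}).

Since $\tau(\tau-n)<0$, for small $x_1$ we have $\mathcal{L}x^\tau\leq-C^{-1}x^\tau$ and $|\mathcal{L}1|\leq Cx^\tau$. So for large $\Lambda$ the function $1+\Lambda x^\tau$ is a supersolution and $1-\Lambda x^\tau$ is a subsolution. The former lies between two positive constants. Therefore the maximum principle holds for $\mathcal{L}$ on $\{0<x\leq x_1\}$, with the limit at $x=0$ treated as a boundary value.

Taking $f_0=t$ and $f_1=t+u_t$, and comparing with $\pm\Lambda x^\tau$, we get $|u_t|\leq Cx^\tau$. Taking $f_0=t+u_t$ and $f_1=t'+u_{t'}$, we get $\mathcal{L}w_I=0$. As $w_I\geq0$ and $w_I\to1$ when $x\to0$, it follows that $w_I\geq1-\Lambda x^\tau$, provided also $\Lambda\geq x_1^{-\tau}$. A bound on the integral of $w_I$ gives a bound on $\{x=x_1/2\}$ by the Harnack inequality, and then $w_I\leq1+Cx^\tau$ for $x\leq x_1/2$. The derivative bounds follow from Schauder estimates.
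\end{proof}

By Lemma \ref{decay} and (\ref{density}), the renormalized volume between two of our hypersurfaces,
$$v(I)=\lim_{b\to\infty}\left(\int_{(\Omega_{t'}\setminus\Omega_t)\cap\{\rho\leq b\}}\theta e^\psi dv_g-|I|\,|T'|\,\frac{e^{(n-1)b}}{n-1}\right),$$
is well defined. It is additive in $I$. The translates of $\Omega_L\setminus\Omega_0$ under the deck group are disjoint, so this set projects injectively to $M$, up to a null set. Hence
\begin{equation}\label{total}
v([0,L])\leq L\,|T'|\,\W(M).
\end{equation}

For a weighted minimal hypersurface with unit normal $\nu$ and second fundamental form $A$, the Jacobi operator is
$$J=\Delta_\Sigma+\langle\nabla^\Sigma\psi,\nabla^\Sigma\,\cdot\,\rangle+|A|^2+Ric(\nu,\nu)-\nabla^2\psi(\nu,\nu).$$

\begin{lem}\label{leaf}
Let $I\subset[0,L]$ be an interval with endpoints in $L\mathbb{Q}$. There are $t\in I$ and a locally minimizing boundary $\p\Omega$ in $\hat U'$ with the following properties.
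\begin{enumerate}
\item $E'=\p\Omega\cap\{x\leq x_1/4\}$ is a graph $z=t+O(x^\tau)$, and the part of $\p\Omega\cap\{x\geq x_1/4\}$ lying over $\bar U$ is compact.
\item Let $\Sigma^+$ be the component of the regular part of $\p\Omega$ containing $E'$. There is a function $N>0$ on $\Sigma^+$ with $JN=0$ and
\begin{equation}\label{lapse}
xN=1+\tfrac12x^{n-1}Q(\p_z,\p_z)|_{z=t}+O(x^\tau)\quad\text{on }E'.
\end{equation}
\item We have
$$\lim_{b\to\infty}\left(\int_{\Sigma^+\cap\{\rho\leq b\}}\theta e^\psi N\,dA-|T'|\frac{e^{(n-1)b}}{n-1}\right)\leq\frac{v(I)}{|I|}.$$
\end{enumerate}
\end{lem}

\begin{proof}
By repeated bisection we find nested intervals $I_j=[t_j,t_j']\subset I$, shrinking to a point $t$, with $v(I_j)/|I_j|\leq v(I)/|I|$. Let $D_j$ be the part of $\Omega_{t_j'}\setminus\Omega_{t_j}$ in $\{x>x_1/4\}$. By (\ref{density}),
\begin{equation}\label{split}
\begin{split}
\frac{v(I_j)}{|I_j|}={}&\frac1{|I_j|}\int_{D_j}\theta e^\psi dv_g-\frac{|T'|}{n-1}\left(\frac{x_1}4\right)^{1-n}\\
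&+\int_{\{x<x_1/4\}}\left((1+\omega_j)w_{I_j}-1\right)x^{-n}dx\,dy,
\end{split}
\end{equation}
where $\omega_j$ is an average of $\omega$ in $z$. The last integral is bounded below, by Lemma \ref{decay} and because $\tau>n-1$. So the first term on the right is bounded above. The last assertion of Lemma \ref{decay} now gives $w_{I_j}=1+O(x^\tau)$ uniformly in $j$. A subsequence converges to a function $w=1+O(x^\tau)$.

Since $\theta>0$, the monotone sequences $\Omega_{t_j}$ and $\Omega_{t_j'}$ have the same limit $\Omega$. Its boundary is locally minimizing and inherits the bounds in Lemma \ref{family} and the bound on $u_t$ in Lemma \ref{decay}. Over $\bar U\cap\{x\geq 3a_0/4\}$ the lower density bound holds with uniform constants, because the deck group acts cocompactly there. Together with Lemma \ref{family} (2) and (3), this shows that $z$ is bounded on the part of $\p\Omega$ over $\bar U$. This proves (1).

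Near each compact subset of $\Sigma^+$, the boundaries of $\Omega_{t_j}$ and $\Omega_{t_j'}$ are eventually normal graphs of functions $f_j\leq0\leq f_j'$ which tend to zero smoothly. The function $N_j=(f_j'-f_j)/|I_j|\geq0$ solves a linear elliptic equation whose coefficients converge to those of $J$. On $E'$ it converges to $w\langle\p_z,\nu\rangle_g$. If $E'$ is the graph $z=t+u$, this limit is $w/|d(z-u)|_g$, which has the expansion (\ref{lapse}) because $|du|_{\bar g}^2=O(x^{2\tau-2})$. By the Harnack inequality, a subsequence of $N_j$ converges on all of the connected manifold $\Sigma^+$ to a positive solution of $JN=0$.

Finally we pass to the limit in (\ref{split}). The lower limit of the first term is at least the integral of $\theta e^\psi N$ over any compact subset of $\Sigma^+\cap\{x>x_1/4\}$. The last term converges by dominated convergence. This gives (3).
\end{proof}

Let $\Sigma$ be the component of $\Sigma^+\cap\hat U$ containing $E'$. Let $Z$ be the compact set of singular points of $\p\Omega$ lying over $\bar U$. Note that if we remove $E'$ and a neighborhood of $Z$ from $\Sigma$, the remainder is relatively compact in $\Sigma^+$. Put $J_0=J-|A|^2$.

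\begin{lem}\label{blowup}
Suppose that $Z\neq\emptyset$. There are a smooth function $\Psi>0$ on $\Sigma^+$ and balls $B(q_i,r_i)\subset\hat M$ with $q_i\in Z$ such that:
\begin{enumerate}
\item $\Psi=N$ on $E'$, and $\Psi$ is integrable on $\Sigma\setminus E'$;
\item $J_0\Psi/\Psi\to-\infty$ at $Z$;
\item for every $\epsilon>0$, finitely many of the balls with $r_i<\epsilon$ cover $Z$;
\item $\Psi\geq2^{4-m}r_i^{-2}$ on $\Sigma\cap\bar B(q_i,2r_i)$ whenever $r_i$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
Here $m\geq8$, and $Z$ has zero $(m-6)$-dimensional Hausdorff measure. For each $j\geq1$ cover $Z$ by finitely many open balls, centered in $Z$, whose radii satisfy $\sum r^{m-6}\leq2^{-j}$. Let $B(q_i,r_i)$ enumerate all these balls. Then (3) holds and $\sum_ir_i^{m-6}\leq1$.

Let $d_i$ be the distance to $q_i$ in $\hat M$. Near $Z$ the mean curvature $-\p_\nu\psi$ of $\Sigma^+$ and the lower order coefficients of $J_0$ are bounded. Hence $|\Delta_\Sigma d_i^2-2(m-1)|\leq Cd_i$, and since $|\nabla^\Sigma d_i|\leq1$,
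$$J_0\,d_i^{4-m}\leq-(m-4)d_i^{2-m}+Cd_i^{3-m}$$
for small $d_i$. Let $G_i=\chi(d_i)d_i^{4-m}$, where $\chi\geq0$ is a fixed cutoff function with small support which equals $1$ near $0$. For every $\Lambda$ there is then a constant $C_\Lambda$, independent of $i$, with $J_0G_i\leq-\Lambda G_i+C_\Lambda$. By the upper density bound, $\int_\Sigma G_i\leq C$.

The series $\Psi_0=\sum_ir_i^{m-6}G_i$ converges smoothly away from $Z$, is integrable on $\Sigma$, and satisfies (4). By (3) and (4) it tends to infinity at $Z$. As $J_0\Psi_0\leq-\Lambda\Psi_0+C_\Lambda$ for all $\Lambda$, it satisfies (2). We obtain $\Psi$ by interpolating between $\Psi_0$ near $Z$ and $N$ away from $Z$.
\end{proof}

If $Z=\emptyset$ we put $\Psi=N$.

\begin{prop}\label{step}
For every $\epsilon>0$, the manifold $\Sigma$ with its induced metric carries functions $\psi',\theta'$ which make it a slice with
$$\W(\Sigma)\leq\frac{v(I)}{|I|\,|T'|}+\epsilon.$$
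If $E'$ is not totally geodesic, this can be achieved for some $\epsilon<0$.
\end{prop}

\begin{proof}
For $0<\delta\leq1/6$ put
$$\Phi=(1-\delta)N+\delta\Psi,\qquad N'=N^{\frac12}\Phi^{\frac12-\delta}\Psi^{\delta},\qquad\psi'=\psi+\log N'.$$
On $E'$ we have $N'=N$. So Lemma \ref{leaf} gives the expansions in (a), with $Q$ replaced by its restriction to $T'\times\{t\}$. Property (b) follows by composing the extension of $p$ with a projection of $\mathbb{T}^{m-2}$ onto the kernel of the chosen homomorphism. Being two-sided, $\Sigma$ is orientable.

\emph{The curvature.} Let $S'$ and $R_{\psi'}$ be the curvatures of $(\Sigma,\psi')$. The Gauss equation, the identity $\Delta\psi=\Delta_\Sigma\psi+\nabla^2\psi(\nu,\nu)+H\p_\nu\psi$ and the equation $H=-\p_\nu\psi$ give
\begin{equation}\label{gauss}
S'=S+|A|^2-2\frac{JN'}{N'}+|\nabla\log N'|^2.
\end{equation}
Write $N'=\prod f_i^{\alpha_i}$ for the three factors above, so that $\sum\alpha_i=1$. Since $JN=0$,
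$$\frac{JN'}{N'}=\lambda\frac{J\Psi}{\Psi}-\left(\sum\alpha_i|\nabla\log f_i|^2-|\nabla\log N'|^2\right),$$
where $\lambda=\delta+(\frac12-\delta)\delta\Psi/\Phi\in[\delta,\frac12]$. The expression in parentheses is nonnegative. Put
$$\mathcal{E}=|A|^2-2\lambda\frac{J\Psi}{\Psi}\geq-2\lambda\frac{J_0\Psi}{\Psi}.$$
From (\ref{gauss}) and the inequality $\frac1{k+1}|\nabla^\Sigma\psi'|^2\leq\frac1k|\nabla\psi|^2+|\nabla\log N'|^2$ we obtain
\begin{equation}\label{gain}
R_{\psi'}\geq R_\psi+\mathcal{E},\qquad S'\geq S+\mathcal{E}+\tfrac13|\nabla\log\Phi|^2.
\end{equation}
On $E'$ we have $\mathcal{E}=|A|^2$. In a neighborhood of $Z$ which does not depend on $\delta$ we have $\mathcal{E}\geq0$, and for fixed $\delta$ we have $\mathcal{E}\to\infty$ at $Z$. The rest of $\Sigma$ is relatively compact in $\Sigma^+$, so there $\lambda\leq C\delta$ and $\mathcal{E}\geq-C\delta$. Define $\theta'$ by
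$$n(n-1)\theta'^{2/n}=n(n-1)\theta^{2/n}+\max(-\mathcal{E},0).$$
Then (c) holds, $\theta'=\theta$ on $E'$, and $\theta'\leq\theta+C\delta$.

\emph{The volume.} The inequality of arithmetic and geometric means gives $N'\leq N+2\delta\Psi$. Both $N$ and $\Psi$ are integrable on $\Sigma\setminus E'$. By Lemma \ref{leaf} (3),
$$\W(\Sigma)\leq\frac{v(I)}{|I|\,|T'|}+C\delta.$$
If $A\neq0$ somewhere on $E'$, then by (\ref{gain}) we can decrease $\theta'$ near that point without violating (c). This lowers $\W(\Sigma)$ by an amount independent of $\delta$. In both cases we now fix $\delta$ so small that the asserted bound holds and $\mathcal{E}\geq-1$.

\emph{Property} (d). We have $S'-(m-1)\geq S-m$. Hence a curve in $\Sigma$ which starts in $E'$ and leaves $\hat K\cup\hat E$ is unstable, because its projection to $M$ is. We claim that $Z$ has an open neighborhood $O$ such that every curve in $\Sigma$ from $E'$ to $O$ is unstable. Then (d) holds, the compact set being the closure of $(\Sigma\cap(\hat K\cup\hat E))\setminus(O\cup E')$.

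Let $d$ be the distance to $Z$ in $\hat M$. By (\ref{gain}) there is $d_0>0$ such that $\{d\leq2d_0\}$ is disjoint from $E'$ and
\begin{equation}\label{zone}
S'-(m-1)\geq4+\tfrac13|\nabla\log\Phi|^2\quad\text{on }\Sigma\cap\{d\leq2d_0\}.
\end{equation}
Let $O$ be a finite union of balls $B(q_i,r_i)$ covering $Z$, with radii as small as required below. Consider a curve from $E'$ to one of them. Reverse it, parametrize it by arclength starting from $s=r_i$, and stop at the first time $s_1$ at which $d=2d_0$. The resulting curve $c$ stays in the region (\ref{zone}), and $c(s)\in\bar B(q_i,s)$. In particular $s_1\geq2d_0$. If $s_1-r_i>\pi$, a sine function shows that $c$ is unstable. So let $s_1\leq4$, and put $s_2=s_1-d_0\geq d_0$.

Since $d_0\leq d(c(s_2))\leq2d_0$, we have $\Phi(c(s_2))\leq C$. By Lemma \ref{blowup} (4), $\Phi(c(2r_i))\geq C^{-1}r_i^{-2}$. Here and below $C$ does not depend on $i$ or on the curve. Let $\eta=\sqrt s$ on $[2r_i,s_2]$, extended linearly so as to vanish at $r_i$ and $s_1$. Put $l=\log(1/r_i)$. Then $\int4\eta'^2ds\leq l+C$. On the other hand, by (\ref{zone}) and the Cauchy--Schwarz inequality,
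$$\int\left(S'-(m-1)\right)\eta^2ds\geq\frac13\int_{2r_i}^{s_2}\left(\frac{d}{ds}\log\Phi\right)^2s\,ds\geq\frac{(2l-C)^2}{3(l+C)}.$$
The right side grows like $4l/3$. So $c$ is unstable once the radii are small enough, and the claim is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Apply Proposition \ref{step} with $I=[0,L]$, and use (\ref{total}).
\end{proof}

\section{Proof of the Volume Comparison}

Theorem \ref{reduction} reduces the comparison to two-dimensional slices. We first check that these have only one end.

\begin{lem}\label{oneend}
If $M$ is a two-dimensional slice, then $M_b$ is compact for $b>\rho_0$.
\end{lem}

\begin{proof}
Let $U\supset K\cup E$ be open, with $U\setminus E$ relatively compact. It suffices to show that $U=M$. Otherwise $\p U$ is nonempty and compact, and there is a shortest curve from $E$ to $\p U$ in the metric $e^{2\psi}g$. This metric has Gauss curvature $\frac12e^{-2\psi}(S+|\nabla\psi|^2)$. Apply the second variation formula to a normal variation of size $e^{\psi/2}\eta$ in this metric, where $\eta$ vanishes at the endpoints. In terms of $g$-arclength it gives
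$$0\leq\int\left(\left(\eta'+\tfrac12\psi'\eta\right)^2-\tfrac12\left(S+|\nabla\psi|^2\right)\eta^2\right)ds\leq\frac12\int\left(4\eta'^2-S\eta^2\right)ds.$$
So the curve is not unstable, which contradicts (d).
\end{proof}

\begin{lem}\label{parallel}
Let $(X,\hat g)$ be a compact connected orientable surface whose boundary is a circle of length $\hat\ell$. Let $\hat K$ be its Gauss curvature and $\hat\kappa$ the geodesic curvature of $\p X$. Let $s$ be the distance to $\p X$, and let $s_*=\max s$. If $F$ is smooth, positive and nonincreasing on $[0,s_*]$ with $F'(s_*)=0$, then
$$\int_X\left(\hat KF(s)+F''(s)\right)d\hat A+F(0)\int_{\p X}\hat\kappa+F'(0)\hat\ell\leq2\pi F(s_*).$$
\end{lem}

\begin{proof}
Let $\ell(t)$ be the length of $\{s=t\}$, and let $G(t)=\int_{\{s\leq t\}}\hat K+\int_{\p X}\hat\kappa$. We use the theorem of Fiala and Hartman (\cite{Ha}, \cite[Chapter 4]{SST}; see also \cite{BH1}). It says that for almost every $t$ the set $\{s=t\}$ is a finite disjoint union of piecewise smooth circles, and that
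$$\ell(t_2)-\ell(t_1)\leq\int_{t_1}^{t_2}\left(2\pi\chi(\{s\leq t\})-G(t)\right)dt$$
for almost all $t_1<t_2$ and also for $t_1=0$. For almost every $t\in(0,s_*)$ the surface $\{s\leq t\}$ is connected and has at least two boundary components, so its Euler characteristic is nonpositive. Hence, outside a null set, the function $\ell(t)-\hat\ell+\int_0^tG$ is nonpositive and nonincreasing. Its integral against $-F''$ is therefore nonnegative. By the coarea formula this means
$$-\int_0^{s_*}F'G\,dt\leq-F'(0)\hat\ell-\int_XF''(s)\,d\hat A.$$
On the other hand,
$$\int_X\hat KF(s)\,d\hat A+F(0)\int_{\p X}\hat\kappa=F(s_*)G(s_*)-\int_0^{s_*}F'G\,dt,$$
and $G(s_*)=2\pi\chi(X)\leq2\pi$.
\end{proof}

\begin{prop}\label{bound}
Every slice satisfies
$$\W(M)\geq\W_0:=-\frac1{2(n-1)}\left(\frac{4\pi}{(n-1)\beta}\right)^{n-1}.$$
\end{prop}

\begin{proof}
By Theorem \ref{reduction} we may assume that $m=2$. Then $k=n-2$, $T$ is a circle of length $\beta$, and $Q$ is a function on $T$. We apply Lemma \ref{parallel} to $X=M_b$ with the conformal metric $\hat g=e^{-2\psi/k}g$. Put $a=e^b$. The integral
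$$\int_{r_0}^a\frac{dr}{r^2\sqrt{1-(r_0/r)^{n-1}}}$$
depends continuously on $r_0\in(0,a)$. It tends to $\infty$ as $r_0\to0$ and to $0$ as $r_0\to a$. Choose $r_0$ so that it equals $s_*$. Then there is a smooth decreasing function $r$ on $[0,s_*]$ with
$$r'^2=r^4\left(1-(r_0/r)^{n-1}\right),\qquad r(0)=a,\qquad r(s_*)=r_0.$$
The function $F=r^k$ satisfies $F'(s_*)=0$ and
\begin{equation}\label{ode}
2F''-\frac{k+1}k\,\frac{F'^2}F=(n-1)(n-2)r^n.
\end{equation}

If $\kappa$ is the geodesic curvature of $\p X$ for $g$, then
\begin{align*}
R_\psi\,dA&=2\hat K\,d\hat A-\frac{k+1}k\left(2\Delta\psi+|\nabla\psi|^2\right)dA,\\
\hat\kappa\,d\hat\ell&=\left(\kappa-\frac1k\p_\nu\psi\right)d\ell.
\end{align*}
Multiply the first identity by the Lipschitz function $F(s)$ and integrate by parts. Then use
$$\left(2\langle\nabla F,\nabla\psi\rangle-F|\nabla\psi|^2\right)dA\leq\frac{|\nabla F|^2}F\,dA=\frac{F'^2}F\,d\hat A,$$
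together with Lemma \ref{parallel} and (\ref{ode}). With $q=re^{-\psi/k}$, the result is
\begin{multline*}
\int_X\left(R_\psi q^{n-2}+(n-1)(n-2)q^n\right)e^\psi dA\\
\leq4\pi r_0^{k}-2F'(0)\hat\ell-2a^k\int_{\p X}(\kappa+\p_\nu\psi)\,d\ell.
\end{multline*}
By (c) and Young's inequality $n\theta^{2/n}q^{n-2}\leq2\theta+(n-2)q^n$, the left side is at least $-2(n-1)\int_X\theta e^\psi dA$. Also
$$2F'(0)=-2ka^{n-1}\sqrt{1-(r_0/a)^{n-1}}\geq-2ka^{n-1}+kr_0^{n-1}.$$
Therefore
\begin{equation}\label{twodim}
\begin{split}
2(n-1)\int_X\theta e^\psi dA\geq{}&\left(2a^k\int_{\p X}(\kappa+\p_\nu\psi)\,d\ell-2ka^{n-1}\hat\ell\right)\\
&+\left(k\hat\ell r_0^{k+1}-4\pi r_0^k\right).
\end{split}
\end{equation}

On $\p X$, property (a) gives $\kappa+\p_\nu\psi=n-1+O(a^{-\tau})$ and
\begin{align*}
a^{-1}\int_{\p X}d\ell&=\beta+\frac{a^{1-n}}2\int_TQ+O(a^{-\tau}),\\
\hat\ell&=\beta+\frac{(k+1)a^{1-n}}{2k}\int_TQ+O(a^{-\tau}).
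\end{align*}
So the terms containing $Q$ cancel in the first parenthesis of (\ref{twodim}), which equals $2\beta a^{n-1}+o(1)$ as $b\to\infty$. The second parenthesis is at least its minimum over all $r_0>0$, namely $-\hat\ell\,(4\pi/((n-1)\hat\ell))^{n-1}$. Since $\hat\ell\to\beta$, the proposition follows.
\end{proof}

We can now prove the theorems stated in Sect.1.

\begin{proof}[Proof of Theorem \ref{main}]
The region $\{r\leq r_1\}$ of the soliton has volume $|T|(r_1^{n-1}-\mu)/(n-1)$. Hence $\V(\tilde g)=-|T|\mu/(2(n-1))=|T|\W_0$. A filling with $R\geq-n(n-1)$ is a slice with $\psi=0$ and $\theta=1$, for which (d) holds with $K\cup E=M$. So Proposition \ref{bound} gives $\V(g)\geq|T|\W_0$.
\end{proof}

The argument proves more. Since $Q$ is trace-free, every filling has $R=-n(n-1)+O(x^\tau)$. Let $R_-=\max(-R,0)$. We may take for $\theta$ the maximum of $(R_-/(n(n-1)))^{n/2}$ and a small positive constant. It follows that \emph{every} filling, whatever its curvature, satisfies
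\begin{equation}\label{integral}
\V(g)+\int_M\left(\left(\frac{R_-}{n(n-1)}\right)^{n/2}-1\right)dv_g\geq\V(\tilde g).
\end{equation}

\begin{proof}[Proof of Theorem \ref{rigidity}]
\emph{Step 1: $g$ is Einstein.} By (\ref{integral}) we have $R\equiv-n(n-1)$, and $g$ minimizes the left side of (\ref{integral}) among fillings. The first variation of that expression in the direction of a compactly supported tensor $\dot g$ is
$$\frac1{2(n-1)}\int_M\langle Ric+(n-1)g,\dot g\rangle\,dv_g.$$
So $Ric=-(n-1)g$.

\emph{Step 2: the tensor $Q$.} By (\ref{expansion}), the curvature tensor of $g$ differs from the tensor of constant curvature $-1$ by a tensor $W=O(x^{n-1})$, which is the Weyl tensor. The Riccati equation for the level sets of $\rho$ gives, for parallel vector fields $Y,Y'$ on $T$,
\begin{equation}\label{weyl}
\langle W(xY,\p_\rho)\p_\rho,xY'\rangle=-\frac{(n-1)(n-3)}2\,x^{n-1}Q(Y,Y')+o(x^{n-1}).
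\end{equation}

Carry out the construction of Sect.2 on $M$. By Propositions \ref{step} and \ref{bound}, we have $v(I)\geq|I|\,|T'|\,\W_0$ for every interval $I\subset[0,L]$ with endpoints in $L\mathbb{Q}$. By (\ref{total}) and additivity, equality holds for every such $I$. The last assertion of Proposition \ref{step} then shows that the corresponding end $E'$, which is asymptotic to $\{z=t\}$ for some $t\in I$, is totally geodesic. By the Codazzi equation, $\langle W(X_1,X_2)X_2,\nu\rangle=0$ for all $X_1,X_2$ tangent to $E'$. Since $n\geq4$, (\ref{weyl}) gives $Q(Y,\p_z)=0$ on $\{z=t\}$ for all $Y\perp\p_z$. These values of $t$ are dense, so $\p_z$ is an eigenvector of $Q$ at every point of $T$.

As the homomorphism $\mathbb{T}^{n-2}\to\mathbb{R}/\mathbb{Z}$ varies, $\p_z$ runs through a dense set of unit vectors in $P$. Since $Q$ is trace-free, we conclude that
$$Q=\frac{\mu}{n-1}\left(h_P-(n-2)d\xi^2\right)$$
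for some function $\mu$ on $T$.

\emph{Step 3: the end.} The metric $x^2g$ is $C^2$ up to $x=0$. By \cite[Theorem A]{CDLS}, a $C^1$ diffeomorphism of a collar, equal to the identity on $T$, puts $g$ in geodesic normal form with a complete Fefferman--Graham expansion. As $h$ is flat, this expansion has no logarithms and begins with $x^{-2}(dx^2+h+x^{n-1}Q')$, where $Q'$ is divergence-free \cite{FG}. Along $T$ the differential of the diffeomorphism is conformal, hence equal to the identity. So (\ref{weyl}) gives $Q'=Q$. The equation $\operatorname{div}Q=0$ forces $\mu$ to be constant.

By Biquard's unique continuation theorem \cite{Bi}, two conformally compact Einstein metrics with the same boundary metric and the same coefficient of $x^{n-1}$ agree near infinity, up to a diffeomorphism which fixes the boundary. Hence we may assume that $g=g_\mu$ for large $r$.

\emph{Step 4: the interior.} Einstein metrics are real analytic. For $g_\mu$ we have $|W|=c_n|\mu|r^{1-n}$ with $c_n>0$. If $\mu<0$, then by analyticity $|W|^2$ blows up in finite time along an inward normal geodesic, which is impossible. If $\mu=0$, then $g$ is hyperbolic, and the normal exponential map is a Riemannian covering from $(\mathbb{R}\times T,d\rho^2+e^{2\rho}h)$ to $M$. This is also impossible, because the injectivity radius of $M$ has a positive lower bound.

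So $\mu>0$. Let $X=\mathbb{R}^2\times\mathbb{R}^{n-2}$ carry the complete smooth metric $g_\mu$, in which $\xi$ has period $\beta_\mu=\frac{4\pi}{n-1}\mu^{-1/(n-1)}$. A local isometry between complete simply connected analytic manifolds extends to a global one. Hence $X$ is the universal cover of $M$. The covering map preserves $|W|$. So for large $r_1$ the preimage of the end $\{r>r_1\}$ of $M$ is the connected set $\{r>r_1\}\subset X$. On this set the map is a linear covering $(\mathbb{R}/\beta_\mu\mathbb{Z})\times P\to T$ of the level sets of $r$, preserving $\p_\xi$. Thus $\beta_\mu\in\beta\mathbb{Z}$, and the rotation $\xi\mapsto\xi+\beta$ is a deck transformation. It has fixed points in $X$, so it is the identity. Therefore $\beta=\beta_\mu$, and $M$ is the AdS soliton.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
We may assume that $\tau<m+1$. Let $N_0$ be a smooth function on $X$ which equals $e^\rho(1-\frac12e^{-m\rho}\tr_hQ)$ on the end. Then $(\Delta-m)N_0=O(e^{(1-\tau)\rho})$. We also have
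$$(\Delta-m)e^{s\rho}=\left((s-1)(s+m)+o(1)\right)e^{s\rho},$$
and $-m<1-\tau<1$. So the minimum of $e^{(1-\tau)\rho}$ and a small constant is a barrier. It yields a solution $N=N_0+O(e^{(1-\tau)\rho})$ of $\Delta N=mN$, which is positive by the maximum principle.

Let $n=m+1$. The metric $g=\gamma+N^2dz^2$ on $X\times\mathbb{R}/\mathbb{Z}$ has $R(g)=R(\gamma)-2m\geq-n(n-1)$. It is a filling of $T\times\mathbb{R}/\mathbb{Z}$, with the same $\beta$ and with the trace-free tensor $Q-(\tr_hQ)dz^2$. Moreover
$$\int_{X_b}N=\frac1m\int_{\p X_b}\p_\nu N=\frac{|T|}me^{mb}+\frac12\int_T\tr_hQ+o(1).$$
So $\V(g)=\frac12\int_T\tr_hQ$, and the inequality is that of Theorem \ref{main}.

If equality holds, then $g$ is the soliton by Theorem \ref{rigidity}. An isometry of the soliton preserves $r$, so it is determined by its action on the torus at infinity. Hence the reflection $z\mapsto-z$ of $g$ is the corresponding reflection of the soliton. The manifold $X$ is a component of its fixed point set, and so it has the stated metric.
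\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
We attach a quasi-spherical end, following \cite{ST} and \cite[Section 3]{Mc}. In a soliton the length of the fibers of $\{r=r_1\}$ increases from $0$ to $\infty$ with $r_1$. So $\tilde\Omega$ exists. Outside $\tilde\Omega$ write $\tilde g=d\rho^2+\gamma_\rho$, $\rho\geq\rho_1$. The metrics $\gamma_\rho$ are flat. By the Gauss and Riccati equations, the mean curvature $\tilde H(\rho)>0$ of the level sets satisfies $\tilde H'+\tilde H^2=(n-1)^2$. The metric $u^2d\rho^2+\gamma_\rho$ has $R=-n(n-1)$ if
$$\tilde H\p_\rho u=u^2\Delta_{\gamma_\rho}u+\frac{n(n-1)}2(u-u^3).$$
We solve this equation with $u=\tilde H/H$ at $\rho=\rho_1$. By comparison with spatially constant solutions and parabolic estimates, $u$ exists for all $\rho\geq\rho_1$ and $u=1+O(e^{-n\rho})$.

Gluing this end to $\Omega$ gives a filling $g'$, apart from a corner along $\p\Omega$ where the induced metrics and the mean curvatures agree. By \cite[Proposition 3.1]{Mi}, $g'$ is a uniform limit of smooth metrics which agree with it outside shrinking neighborhoods of $\p\Omega$ and whose scalar curvatures are uniformly bounded below. Applying (\ref{integral}) to these metrics, we get $\V(g')\geq\V(\tilde g)$.

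Now consider
$$\mathcal{M}(b)=\int_{\{\rho_1\leq\rho\leq b\}}(u-1)\,dv_{\tilde g}+\frac1{n-1}\int_{\{\rho=b\}}\tilde H\left(1-u^{-1}\right).$$
The two differential equations above give
$$\mathcal{M}'(b)=-\frac{n-2}2\int_{\{\rho=b\}}\frac{(u-1)^2}u\leq0.$$
Hence
\begin{align*}
0\leq\V(g')-\V(\tilde g)&=\vol(\Omega)-\vol(\tilde\Omega)+\lim_{b\to\infty}\mathcal{M}(b)\\
&\leq\vol(\Omega)-\vol(\tilde\Omega)+\frac1{n-1}\int_{\p\Omega}(\tilde H-H),
\end{align*}
which is the first assertion.

If $R(g)\geq0$, we apply this to $\epsilon^2g$. The boundary of the comparison region is then a thin tube around the core of the soliton, with fibers of length $\epsilon\beta$, so its mean curvature satisfies $\epsilon\tilde H\to2\pi/\beta$ as $\epsilon\to0$. Dividing by $\epsilon^{n-2}$, we obtain
$$\int_{\p\Omega}H\leq(n-1)\epsilon^2\vol(\Omega)+\epsilon\tilde H\,|\p\Omega|,$$
and the second assertion follows by letting $\epsilon\to0$.
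\end{proof}

\end{document}
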